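\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem*{question}{Question}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Sp}{\mathbb S}
\newcommand{\D}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,d}

\begin{document}

\title[An ABP estimate without ellipticity for stable operators]
{An Aleksandrov-Bakelman-Pucci estimate without ellipticity for stable operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35B50, 35R09, 35B45, 35B65, 60G52}

\begin{abstract}
We prove Aleksandrov's maximum principle, in its determinant form, for the
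nonlocal operators
\[
 L_au(x)=-\int_{\Sp^{n-1}}|\theta\cdot\nabla|^\sigma u(x)\,a(x,d\theta),
 \qquad 0<\sigma<2 .
\]
The measures $a(x,\cdot)$ may be singular and are merely measurable in $x$, and
no uniform upper or lower bound is imposed on them. If $L_au\ge-f$ in $B_1$ and
$u\le0$ outside $B_1$, then
\[
 \sup u^+\le C\Bigl\|\frac f{\D(a)}\Bigr\|_{L^p(B_1)},\qquad
 \D(a)=\frac1n\inf_{|\det T|=1}\int|T\theta|^\sigma a(d\theta),
\]
where $p<\infty$ and $C$ depend only on $n$ and on a lower bound for $\sigma$.
Krylov's estimate for degenerate stable integrals and an $L^p$ to $L^\infty$
bound for the fractional Monge-Amp\`ere operator follow. We find the exact range
of exponents in two cases: it is $p>n$ when $\sigma=1$, in every dimension, and
$p\ge2$ when $n=2$ and $\sigma>1$. We also prove a nonlocal Nirenberg theorem: in
the plane, bounded Lipschitz solutions of Isaacs equations built from uniformly
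nondegenerate stable operators are classical, with no convexity assumption.
\end{abstract}

\maketitle

\noindent\textbf{Keywords:} Nonlocal elliptic equations;
Aleksandrov-Bakelman-Pucci estimate; stable operators; Krylov estimate; Isaacs
equations.

\section{Introduction}

Let $n\ge2$ and let $A(x)$ be a positive definite matrix. Aleksandrov's maximum
principle states that if $\operatorname{tr}(A(x)D^2u)\ge-f$ in the unit ball
$B_1$, with $f\ge0$, and $u\le0$ on $\partial B_1$, then
\begin{equation}\label{classical}
 \sup_{B_1}u^+\le C_n\Bigl\|\frac f{(\det A)^{1/n}}\Bigr\|_{L^n(\Gamma)},
\end{equation}
where $\Gamma$ is the upper contact set of $u$; see \cite[Theorem~9.1]{GT01}.
Neither the constant nor the exponent depends on the operator. The
Aleksandrov-Bakelman-Pucci (ABP) estimate for uniformly elliptic equations is a
special case. The determinant form is what is needed for degenerate diffusions
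and for the Monge-Amp\`ere equation.

Write $\delta_yu(x)=u(x+y)+u(x-y)-2u(x)$ and let $0<\sigma<2$. Jiang and
Xu~\cite{JX26} recently showed that operators of the form
\begin{equation}\label{kernel}
 \int_{\R^n}\delta_yu(x)\frac{k(x,y)}{|y|^{n+\sigma}}\dd y
\end{equation}
need not satisfy an ABP estimate in any $L^p$ with $p<\infty$, even when $k$ is
uniformly close to a positive constant. Their coefficient depends on $|y|$. A
second-order operator with frozen coefficients is scale invariant, and we study
the nonlocal operators that share this property.

Let $\Sp$ be the unit sphere. For $\theta\in\R^n$ and a finite nonnegative
measure $a$ on $\Sp$, set
\begin{equation}\label{operator}
 \Delta_\theta u(x)=c_\sigma\int_0^\infty\delta_{r\theta}u(x)\frac{dr}{r^{1+\sigma}},
 \qquad L_au(x)=\int_\Sp\Delta_\theta u(x)\,a(d\theta),
\end{equation}
where $c_\sigma$ is chosen so that $\Delta_\theta$ has symbol
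$-|\xi\cdot\theta|^\sigma$. The operators $L_a$ are the generators of all
symmetric $\sigma$-stable processes. When $a=a(x,\cdot)$ depends on $x$, they
include \eqref{kernel} with $k$ homogeneous of degree zero in $y$, and singular
operators such as $\sum_ia_i(x)\Delta_{e_i}$. Define
\begin{equation}\label{determinant}
 \D(a)=\frac1n\inf_{|\det T|=1}\int_\Sp|T\theta|^\sigma a(d\theta),\qquad
 \lambda(a)=\min_{|\xi|=1}\int_\Sp|\xi\cdot\theta|^\sigma a(d\theta).
\end{equation}
For $\sigma=2$ these are $(\det A)^{1/n}$ and the least eigenvalue of
$A=\int\theta\otimes\theta\,a(d\theta)$. For every $\sigma$ one has
$\lambda(a)/n\le\D(a)\le a(\Sp)$, and
$\D(\sum a_i\delta_{e_i})=(a_1\cdots a_n)^{1/n}$.

\begin{question}
Does \eqref{classical} hold for the operators \eqref{operator}, with $\D(a)$ in
place of $(\det A)^{1/n}$, and with a constant and an exponent that do not depend
on the operator? If so, for which exponents?
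\end{question}

The ABP estimate of Caffarelli--Silvestre~\cite{CS09} for \eqref{kernel} involves
local suprema of $f$ and is not an integral estimate.
Guillen--Schwab~\cite{GS12} treat the kernels $k(x,y)=y^TA(x)y/|y|^2$ with
$A\ge0$ and $\operatorname{tr}A$ bounded below, and bound $\sup u^+$ by
$C\|f\|_\infty^{1-\sigma/2}\|f\|_n^{\sigma/2}$. For kernels of this form,
Kitano~\cite{Kitano22} removes the $L^\infty$ norm and Yu~\cite{Yu16} deduces
$W^{\sigma,\eps}$ estimates. These results rest on the fact that, for this
finite-dimensional family, a Riesz potential of $u$ satisfies a second-order
inequality. The operators in the family also cannot degenerate in one direction,
because $\lambda(a)$ is always comparable to $a(\Sp)$. An Aleksandrov estimate for
second-order kinetic equations was found recently, see \cite{LMM26}; we do not use
it. We know of no earlier estimate of determinant type for purely nonlocal
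operators in dimension $n\ge2$.

Our main theorem answers the first part of the question. Let $\mathcal U$ be the
class of bounded $u\in C(\R^n)\cap C^2(B_1)$ with $u\le0$ in $\R^n\setminus B_1$.
The role of the contact set is played by
\[
 \Gamma_u=\{x\in B_1:\ u(x)>0,\ \Delta_\theta u(x)\le0\text{ for all }\theta\in\Sp\}.
\]

\begin{theorem}\label{main}
Let $n\ge2$ and $0<\sigma_0\le\sigma<2$. There exist $p<\infty$ and $C$, depending
only on $n$ and $\sigma_0$, with the following property. Let $a(x,\cdot)$ be any
measurable family of finite measures with $\D(a(x,\cdot))>0$. If
$u\in\mathcal U$, $f\ge0$, and $L_au\ge-f$ almost everywhere in $\Gamma_u$, then
\begin{equation}\label{abp}
 \sup_{B_1}u^+\le C\Bigl\|\frac f{\D(a)}\Bigr\|_{L^p(\Gamma_u)} .
\end{equation}
\end{theorem}

In particular, if $k\ge\lambda_0>0$ in \eqref{kernel} is homogeneous of degree
zero in $y$, then $\sup u^+\le C\lambda_0^{-1}\|f\|_p$, and neither $C$ nor $p$
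depends on an upper bound for $k$. By \cite{JX26}, homogeneity cannot be dropped.
The next two consequences use the absence of ellipticity constants in an essential
way. The first concerns the fractional Monge-Amp\`ere operator of
Caffarelli--Charro~\cite{CC15},
\[
 \mathcal Mw(x)=\inf_{\det A=1}\int_{\R^n}\frac{\delta_yw(x)}{|A^{-1}y|^{n+\sigma}}\dd y .
\]

\begin{corollary}\label{mongeampere}
Let $p$ be as in Theorem~\ref{main}. If $-w\in\mathcal U$, then
$\sup w^-\le C\|(\mathcal Mw)^+\|_{L^p(B_1)}$, with $C=C(n,\sigma_0)$.
\end{corollary}

The second is the stable counterpart of Krylov's estimate for degenerate It\^o
processes \cite[Chapter~2]{Krylov80}.

\begin{corollary}\label{krylov}
Let $Z$ be a L\'evy process with generator $L_{a_0}$, where $\D(a_0)>0$. Let $A_t$
be a locally bounded predictable matrix process, let
$X_t=x+\int_0^tA_s\dd Z_s$, and let $\tau$ be the exit time of $X$ from $B_1$.
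With $p$ as in Theorem~\ref{main}, every Borel function $f\ge0$ satisfies
\[
 \mathbb E\int_0^\tau|\det A_t|^{\sigma/n}f(X_t)\dd t
 \le\frac{C(n,\sigma_0)}{\D(a_0)}\|f\|_{L^p(B_1)} .
\]
\end{corollary}

In two cases we answer the second part of the question. In both, the threshold is
Aleksandrov's exponent $n$.

\begin{theorem}\label{sharp}
Let $1\le p<\infty$, and consider the conclusion of Theorem~\ref{main} with this
exponent and a constant $C=C(n,\sigma,p)$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item If $\sigma=1$ and $n\ge2$, it holds if and only if $p>n$.
\item If $1<\sigma<2$ and $n=2$, it holds if and only if $p\ge2$.
\end{enumerate}
\end{theorem}

We do not determine the best exponent in the remaining cases. The proof shows
that $p\ge n$ is necessary whenever $\sigma>1$.

The identity behind part (ii) also gives regularity. Nirenberg~\cite{Nirenberg53}
proved $C^{2,\alpha}$ estimates for all uniformly elliptic equations $F(D^2u)=0$
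in the plane; such estimates fail in dimension five \cite{NTV12}. For nonconvex
nonlocal equations, the $C^{1,\alpha}$ estimate of \cite{CS09} does not in general
give classical solutions when $\sigma>1$.

\begin{theorem}\label{nirenberg}
Let $n=2$, $1<\sigma<2$, and $\lambda_0>0$. Let $a_{ij}$ be an arbitrary family of
measures on $\Sp$ with $a_{ij}(\Sp)\le1$ and $\lambda(a_{ij})\ge\lambda_0$, and
let $\|c_{ij}\|_{C^{0,1}(B_1)}\le M$. Suppose that $\|u\|_{C^{0,1}(\R^2)}\le M$
and that
\begin{equation}\label{isaacs}
 Iu:=\inf_i\sup_j\bigl(L_{a_{ij}}u+c_{ij}(x)\bigr)=0\quad\text{in }B_1
\end{equation}
in the viscosity sense. Then $\|u\|_{C^{\sigma+\alpha}(B_{1/2})}\le CM$, where
$\alpha>0$ and $C$ depend only on $\sigma$ and $\lambda_0$.
\end{theorem}

Like Fabes--Stroock~\cite{FS84} and Jiang--Xu, we work with the adjoint equation.
Section~\ref{sec:prelim} contains a comparison lemma and the basic properties of
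adjoint measures. Section~\ref{sec:nonconcentration} shows that an adjoint measure
can concentrate only where it is degenerate on average, and uses affine invariance
to turn this into a power law. Section~\ref{sec:periodic} proves an inequality with
the optimal exponent on the torus. The main results are proved in
Section~\ref{sec:proofs}, and the singular integral bounds in
Appendix~\ref{sec:appendix}.

\section{Preliminaries and adjoint measures}\label{sec:prelim}

Unless stated otherwise, constants depend only on $n$ and $\sigma_0$. Recall that
$c_\sigma$ is comparable to $2-\sigma$ for $\sigma_0\le\sigma<2$. For a matrix $T$,
let $Ta$ be the image of $|T\theta|^\sigma a(d\theta)$ under
$\theta\mapsto T\theta/|T\theta|$. Since $\Delta_{t\theta}=|t|^\sigma\Delta_\theta$,
\begin{equation}\label{covariance}
 L_{Ta}=\int_\Sp\Delta_{T\theta}\,a(d\theta),\qquad
 \D(Ta)=|\det T|^{\sigma/n}\D(a).
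\end{equation}
As an infimum of continuous linear functionals, $\D$ is concave and weakly upper
semicontinuous.

Fix $\zeta\in C_c^\infty(\R^n)$ with
\begin{equation}\label{zeta}
 0\le\zeta\le C,\qquad \Delta_\theta\zeta\le-1\ \text{ on }\overline{B_1}
 \text{ for all }\theta\in\Sp .
\end{equation}
A large multiple of a radially nonincreasing function equal to $10-|x|^2$ on $B_3$
will do. Indeed, for $|x|\le1$ its second differences are nonpositive, and they
equal $-2|y|^2$ when $|y|\le2$.

For $u\in\mathcal U$ and $x\in B_1$, define
\[
 F_u(x)=\inf\bigl\{(-L_au(x))^+/\D(a):\ \D(a)>0\bigr\}.
\]
This function is locally bounded and upper semicontinuous. If
$\Delta_\theta u(x)>0$ for some $\theta$, then $F_u(x)=0$, as one sees by adding a
small multiple of the surface measure to $\delta_\theta$. Thus \eqref{abp} follows
from
\begin{equation}\label{abpF}
 \sup u^+\le C\|F_u\|_{L^p(\{u>0\})}.
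\end{equation}
For $k>0$ the set $\{u\ge k\}$ is compact in $B_1$. Hence
$F_u\mathbf1_{\{u\ge k\}}$ is a decreasing limit of functions in $C_c(B_1)$.

\begin{lemma}\label{comparison}
Let $u\in\mathcal U$, $k>0$, and $v\in C_b^2(\R^n)$. If $L_av\ge\D(a)F_u$ on
$\{u\ge k\}$ for every measure $a$, then $u\le k+\sup v-v$ in $\R^n$.
\end{lemma}
\begin{proof}
Let $\eps>0$ and suppose that $u+v-\eps\zeta$ has a global maximum at a point
$x\in\{u\ge k\}$. By \eqref{zeta}, $L_a(u+v)(x)\le-\eps a(\Sp)\le-\eps\D(a)$ for
every $a$. Hence $-L_au(x)\ge(F_u(x)+\eps)\D(a)$, contrary to the definition of
$F_u$. The supremum of $u+v-\eps\zeta$ therefore equals its supremum over
$\{u<k\}$, which is at most $k+\sup v$. Let $\eps\to0$.
\end{proof}

The functions $v$ will be obtained by duality from the following objects.

\begin{definition}
A smooth measure is a compactly supported measure on $\R^n\times\Sp$ of the form
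$\mu=m(x,\theta)\dd x\,\nu(d\theta)$, where $\nu$ is a finite measure, $m\ge0$,
and $m$ and all its $x$-derivatives are bounded. We write
\[
 \mu_x=m(x,\cdot)\nu,\qquad
 L^*\mu=\int_\Sp\Delta_\theta m(\cdot,\theta)\,\nu(d\theta)\in L^1\cap L^\infty,
\]
so that $\int\varphi L^*\mu\dd x=\int\Delta_\theta\varphi(x)\dd\mu$ for
$\varphi\in C_b^2(\R^n)$. For $E\subset\R^n$, let $\mu[E]=\int_E\mu_x\dd x$, which
is a measure on $\Sp$. We denote its mass by $\mu(E)$ and set
\[
 N(\mu,E)=\mu(E)+\int_E|L^*\mu|\dd x .
\]
\end{definition}

Let $\Psi(x)=T(x-x_0)$ with $T$ invertible. Define a smooth measure $\mu'$ by
$\mu'[\Psi(E)]=T\mu[E]$. By \eqref{covariance} and the identity
$\Delta_\theta(\varphi\circ\Psi)=(\Delta_{T\theta}\varphi)\circ\Psi$,
\begin{equation}\label{affine}
\begin{gathered}
 \mu'(\Psi(E))=\int_{E\times\Sp}|T\theta|^\sigma\dd\mu,\qquad
 \int_{\Psi(E)}|L^*\mu'|=\int_E|L^*\mu|,\\
 \int_{\Psi(E)}\D(\mu'_x)\dd x=|\det T|^{\sigma/n}\int_E\D(\mu_x)\dd x .
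\end{gathered}
\end{equation}

Let $\mathcal P$ be the compact space of probability measures on $\Sp$, and let
$\eta_s$ be a standard even mollifier. A compactly supported probability measure
$\pi$ on $\R^n\times\mathcal P$ defines $\mu^s_y=\int\eta_s(y-x)\,a\dd\pi(x,a)$.
Disintegration over $\nu=\int a\dd\pi$ shows that $\mu^s$ is a smooth measure of
mass one. For test functions $\varphi$ and for $f\ge0$,
\begin{equation}\label{mollify}
\begin{aligned}
 \int\varphi L^*\mu^s&=\int L_a(\eta_s*\varphi)(x)\dd\pi,\\
 \int f(y)\D(\mu_y^s)\dd y&\ge\int(\eta_s*f)(x)\D(a)\dd\pi .
\end{aligned}
\end{equation}
The same definitions apply on a torus. We use the minimax theorem \cite{Fan53} in
the following form. If $X$ is a compact metric space and $\mathcal H$ is a convex
set of bounded lower semicontinuous functions on $X$, then
\begin{equation}\label{minimax}
 \sup_{H\in\mathcal H}\min_XH=\min_\pi\sup_{H\in\mathcal H}\int H\dd\pi,
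\end{equation}
where $\pi$ ranges over the probability measures on $X$.

Although $L^*$ is nonlocal, the positivity of $\mu$ allows us to cut it off using
only local information.

\begin{lemma}\label{cutoff}
Let $Q$ be an open cube and $0\le\chi\in C_c^\infty(Q)$. For every smooth measure
$\mu$ and every $\varphi\in C_b^2(\R^n)$,
\[
 \Bigl|\int\varphi\,L^*(\chi\mu)\Bigr|\le C_\chi N(\mu,Q)\|\varphi\|_{C^{\sigma/2}(\R^n)} .
\]
\end{lemma}
\begin{proof}
We have
\begin{multline}\label{leibniz}
 \delta_y(\chi\varphi)(x)-\chi(x)\delta_y\varphi(x)\\
 =\varphi(x)\delta_y\chi(x)
 +\sum_\pm\bigl(\chi(x\pm y)-\chi(x)\bigr)\bigl(\varphi(x\pm y)-\varphi(x)\bigr).
\end{multline}
This is bounded by $C_\chi\|\varphi\|_{C^{\sigma/2}}\min\{|y|^{1+\sigma/2},1\}$, so
$|\Delta_\theta(\chi\varphi)-\chi\Delta_\theta\varphi|\le C_\chi\|\varphi\|_{C^{\sigma/2}}$.
It remains to bound
\[
 \int_{Q\times\Sp}\Delta_\theta(\chi\varphi)\dd\mu
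 =\int\chi\varphi L^*\mu-\int_{Q^c\times\Sp}\Delta_\theta(\chi\varphi)\dd\mu .
\]
Outside $Q$ we have $|\Delta_\theta(\chi\varphi)|\le\|\varphi\|_\infty\Delta_\theta\chi$.
The last identity with $\varphi=1$ gives
$\int_{Q^c\times\Sp}\Delta_\theta\chi\dd\mu\le C_\chi N(\mu,Q)$, and the lemma
follows.
\end{proof}

Finally, we need bounds for operators with constant coefficients. We write
$\|\cdot\|_{1,\infty}$ for the weak $L^1$ quasinorm, and $AP$ for the cube
concentric with a cube $P$ and $A$ times as large.

\begin{proposition}\label{singular}
Let $a\in\mathcal P$ satisfy $\lambda(a)\ge\eps>0$. Set $R=(1-L_a)^{-1}$,
$K_\theta=R\Delta_\theta$, $b=\sigma_0/4$, and $q=n/(n-b)$. The following hold for
$h\in L^1\cap L^\infty$ and $\theta,\theta'\in\Sp$, with $C=C(n,\sigma_0,\eps)$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item If $|\int h\varphi|\le\|\varphi\|_{C^{\sigma/2}}$ for all $\varphi\in C_b^2$,
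then $\|Rh\|_1+\|Rh\|_q\le C$.
\item $\|K_\theta h\|_{1,\infty}\le C\|h\|_1$ and
$\|(K_\theta-K_{\theta'})h\|_{1,\infty}\le C|\theta-\theta'|^b\|h\|_1$.
\item If $h$ is supported in a cube $P$ and $\int h=0$, then
$\int_{\R^n\setminus AP}|K_\theta h|\le CA^{-b/2}\|h\|_1$ for $A\ge2\sqrt n$.
\end{enumerate}
\end{proposition}

We postpone the proof to Appendix~\ref{sec:appendix}.

\section{Nonconcentration of adjoint measures}\label{sec:nonconcentration}

This section is devoted to the dual form of Theorem~\ref{main}.

\begin{proposition}\label{powerlaw}
There exist $\vartheta\in(0,1)$ and $C$ such that every smooth measure $\mu$ and
every measurable $E\subset B_1$ satisfy
\[
 \int_E\D(\mu_x)\dd x\le C|E|^\vartheta N(\mu,B_2).
\]
\end{proposition}

Two lemmas prepare the proof. For $l\ge1$, let $\mathcal S_l$ be the partition of
$\Sp$ by the dyadic cubes of side $2^{-l}$. For signed measures on $\Sp$ we use the
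Hilbert norm
\[
 \|a\|^2=\sum_{l\ge1}2^{-l}\sum_{V\in\mathcal S_l}a(V)^2,
\]
for which $\|\delta_\theta\|=1$. For a cube $Q$, set
$a_Q=\mu[Q]/\mu(Q)\in\mathcal P$; terms involving cubes with $\mu(Q)=0$ are
omitted.

The first lemma says that if $a_Q$ is nondegenerate, then $\mu$ cannot concentrate
inside $Q$ unless its average direction changes. The way in which it combines a
weak type estimate with compactness is taken from De
Philippis--Rindler~\cite{DPR16}.

\begin{lemma}\label{onestep}
For every $\eps\in(0,1)$ there exists $\tau=\tau(n,\sigma_0,\eps)>0$ with the
following property. Let $\mu$ be a smooth measure, and let $Q$ be a cube of side at
most one with $\lambda(a_Q)\ge\eps$. Let $\mathcal F$ be a family of disjoint
subcubes whose union $U$ satisfies $|U|\le\tau|Q|$. Then
\begin{equation}\label{onestepineq}
 \mu((1-\eps)Q)\le\eps N(\mu,Q)
 +\frac1\tau\Bigl(\mu(Q\setminus U)+\sum_{P\in\mathcal F}\mu(P)\|a_P-a_Q\|\Bigr).
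\end{equation}
\end{lemma}
\begin{proof}
By \eqref{affine} we may take $Q$ to be the unit cube. Suppose that the assertion
fails along a sequence $\tau\to0$. The order $\sigma\in[\sigma_0,2)$, the measure
$\mu$ and the family $\mathcal F$ depend on $\tau$; all constants below do not.
Normalize $N(\mu,Q)=1$ and write $a=a_Q$. Then
\begin{equation}\label{contra}
 \mu((1-\eps)Q)>\eps,\qquad |U|\le\tau,\qquad
 \mu(Q\setminus U)+\sum_P\mu(P)\|a_P-a\|\le\tau .
\end{equation}
Fix $\chi\in C_c^\infty(Q)$ with $0\le\chi\le1$ and $\chi=1$ on $(1-\eps)Q$. Let
$\rho(x)=\mu_x(\Sp)$, and define a signed measure $\beta$ by
$\beta_x=\chi(x)(\mu_x-\rho(x)a)$. Since $L^*\beta=L^*(\chi\mu)-L_a(\chi\rho)$,
\begin{equation}\label{splitting}
 \chi\rho=g+RL^*\beta,\qquad g=R\bigl(\chi\rho-L^*(\chi\mu)\bigr),
\end{equation}
where $R=(1-L_a)^{-1}$. By Lemma~\ref{cutoff} and
Proposition~\ref{singular}\,(i), $g$ is bounded in $L^1\cap L^q$.

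\smallskip\noindent
\emph{Step 1. Reduction to finitely many directions.}
For $V\in\mathcal S_l$, fix $\theta_V\in V$ and set $\beta_V(x)=\beta_x(V)$. Then
$\sum_{V\in\mathcal S_l}\|\beta_V\|_1\le2$. Let
\[
 G_l=\sum_{V\in\mathcal S_l}K_{\theta_V}\beta_V .
\]
The multiplier of $K_\theta$ is continuous in $\theta$, uniformly in the frequency.
Hence $G_l\to RL^*\beta$ in $L^2$ as $l\to\infty$, for each $\tau$. If
$V'\in\mathcal S_l$ denotes the parent of $V\in\mathcal S_{l+1}$, then
$G_{l+1}-G_l=\sum_V(K_{\theta_V}-K_{\theta_{V'}})\beta_V$, and this sum has at most
$C2^{nl}$ terms. The inequality of Stein and Weiss~\cite{SW69},
\[
 \Bigl\|\sum_{i=1}^Jh_i\Bigr\|_{1,\infty}\le C\log(1+J)\sum_{i=1}^J\|h_i\|_{1,\infty},
\]
and Proposition~\ref{singular}\,(ii) give
$|\{|G_{l+1}-G_l|>2^{-bl/2}\}|\le Cl2^{-bl/2}$. Therefore $G_l\to RL^*\beta$ in
measure, uniformly in $\tau$.

\smallskip\noindent
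\emph{Step 2. Convergence in measure.}
Fix $l$ and $V\in\mathcal S_l$. Let $x_P$ be the center of $P$, and write
$\beta_V=h+\sum_Ph_P$, where
\[
 h_P(x)=\chi(x_P)\bigl(\mu_x(V)-\rho(x)a_P(V)\bigr)\mathbf1_P(x).
\]
Then $\int h_P=0$ and $\sum_P\|h_P\|_1\le2$. Every $P$ has side at most
$\tau^{1/n}$, so \eqref{contra} gives
\[
 \|h\|_1\le\mu(Q\setminus U)+C\tau^{1/n}+2^{l/2}\sum_P\mu(P)\|a_P-a\|\longrightarrow0 .
\]
By Proposition~\ref{singular}\,(ii), $K_{\theta_V}h\to0$ in measure. Take
$A=\tau^{-1/(2n)}$. The set $\bigcup_PAP$ has measure at most $\tau^{1/2}$. Outside
it, the $L^1$ norm of $K_{\theta_V}\sum_Ph_P$ is at most $CA^{-b/2}$, by
Proposition~\ref{singular}\,(iii). Thus $G_l\to0$ in measure as $\tau\to0$, for
each $l$. By Step~1, $RL^*\beta\to0$ in measure. By \eqref{contra}, also
$\chi\rho\to0$ in measure. Hence $g\to0$ in measure.

\smallskip\noindent
\emph{Step 3. The contradiction.}
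Since $g$ is bounded in $L^q$ with $q>1$, it tends to zero in $L^1_{\rm loc}$.
Choose $\psi\in C_c^\infty(\R^n)$ with $0\le\psi\le1$ and $\psi=1$ on $Q$. We have
$|(1-L_a)\psi(x)|\le C(1+|x|)^{-1}$, and $g$ is bounded in $L^1$. It follows that
$\int g\,(1-L_a)\psi\to0$. On the other hand, $\Delta_\theta\psi\le0$ on $Q$, so
\eqref{splitting} gives
\[
 \int g\,(1-L_a)\psi=\int\chi\rho-\int\chi\,\Delta_\theta\psi\dd\mu
 \ge\mu((1-\eps)Q)>\eps .
\]
This contradiction proves the lemma.
\end{proof}

The averages $a_Q$ form a bounded martingale, so they cannot change at many
successive stages. It follows that concentration forces degeneracy. We denote by
$\mathrm M$ the uncentered Hardy-Littlewood maximal operator over open balls.

\begin{lemma}\label{degenerate}
For every $\eps\in(0,1)$ there exists $\delta=\delta(n,\sigma_0,\eps)>0$ with the
following property. Let $N(\mu,B_2)\le1$, and let $O\subset B_{3/2}$ be open with
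$|O|\le\delta$. If $\mathcal B$ is a family of open balls contained in $O$, and
each point belongs to at most $N_0$ of them, then
\[
 \sum_{B\in\mathcal B}\lambda(\mu[B])\le C_nN_0\,\eps .
\]
\end{lemma}
\begin{proof}
Let $\tau$ be given by Lemma~\ref{onestep}. We may decrease it, and we assume that
$\tau<|B_1|(\eps/4)^n$. Let $J$ be a large integer, chosen below in terms of $\eps$
and $\tau$.

\smallskip\noindent
\emph{Step 1. Nested Whitney cubes.}
Set $O_J=O$ and $O_j=\{\mathrm M\mathbf1_{O_{j+1}}>c_n\tau\}$ for $0\le j<J$, where
$c_n>0$ is small. These sets are open, $O_j\supset O_{j+1}$, and
$|O_j|\le C|O_{j+1}|/\tau$. Each point of $O_j$ lies within distance
$C(|O_{j+1}|/\tau)^{1/n}$ of $O_{j+1}$. If $\delta$ is small in terms of $\tau$ and
$J$, then $O_0\subset B_2$ and $|O_0|<1$.

Translate the dyadic grid by $z\in[0,1]^n$, and let $\mathcal W_j$ consist of the
maximal cubes $Q$ of this grid with $3Q\subset O_j$. These cubes partition $O_j$,
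and each cube of $\mathcal W_{j+1}$ is contained in a cube of $\mathcal W_j$. If
$x\in Q\in\mathcal W_j$ and $Q$ has side $\ell$, then $\ell<1$ and
\begin{equation}\label{whitney}
 \ell\le\operatorname{dist}(x,O_j^c)\le4\sqrt n\,\ell .
\end{equation}
Thus $Q$ lies in a ball of comparable volume which meets $O_j^c$. For $c_n$ small
this gives
\begin{equation}\label{sparse}
 |O_{j+1}\cap Q|\le\tau|Q|,\qquad Q\in\mathcal W_j,\quad j<J.
\end{equation}

Let $Z_j=\bigcup_{Q\in\mathcal W_j}Q\setminus(1-\eps)Q$. As in \cite{NTV03}, we
make these boundary layers small by choosing the grid at random. For fixed
$x\in O_j$, \eqref{whitney} leaves at most $C_n$ possible values of $\ell$, and
they do not depend on $z$. For each of them, a uniformly distributed $z$ makes the
position of $x$ in its cube uniformly distributed. Hence $x\in Z_j$ with
probability at most $C_n\eps$, and we can fix $z$ so that
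\begin{equation}\label{layers}
 \sum_{j<J}\mu(Z_j)\le C_n\eps J .
\end{equation}

\smallskip\noindent
\emph{Step 2. Selection of a generation.}
For $j<J$, set
\[
 e_j=\mu(O_j\setminus O_{j+1})+\sum_{Q\in\mathcal W_j}\
 \sum_{P\in\mathcal W_{j+1},\,P\subset Q}\mu(P)\|a_P-a_Q\|^2 .
\]
Let $V_j=\sum_{Q\in\mathcal W_j}\int_{Q\times\Sp}\|\delta_\theta-a_Q\|^2\dd\mu$.
Since $a_P$ is the $\mu$-average of $\delta_\theta$ over $P\times\Sp$, the double
sum in $e_j$ is at most $V_j-V_{j+1}$, and $V_0\le\mu(O_0)\le1$. Therefore
$\sum_{j<J}e_j\le2$. Together with \eqref{layers}, this gives an index $j<J$ with
$e_j\le6/J$ and $\mu(Z_j)\le C_n\eps$.

Call $Q\in\mathcal W_j$ degenerate if $\lambda(\mu[Q])\le\eps\mu(Q)$. By
\eqref{sparse}, Lemma~\ref{onestep} applies to every nondegenerate $Q$, with
$\mathcal F$ the family of cubes of $\mathcal W_{j+1}$ contained in $Q$. Summing
over these cubes and using the Cauchy-Schwarz inequality, we obtain
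\[
 \sum_{Q\text{ nondegenerate}}\mu((1-\eps)Q)\le\eps+\tau^{-1}(e_j+e_j^{1/2})\le2\eps
\]
for $J$ large. Thus the union $Z$ of $Z_j$ and the nondegenerate cubes satisfies
$\mu(Z)\le C_n\eps$.

\smallskip\noindent
\emph{Step 3. Summation over the balls.}
Suppose that $B\in\mathcal B$ meets $(1-\eps)Q$, where $Q\in\mathcal W_j$. Then
$B\subset Q$, since otherwise $|B\cap Q|\ge|B_1|(\eps/4)^n|Q|$, contrary to
\eqref{sparse}. Hence each ball is contained in $Z$ or in a degenerate cube. The
balls contained in $Z$ contribute at most $N_0\mu(Z)$. For a degenerate $Q$, using
the direction that attains $\lambda(\mu[Q])$ gives
\[
 \sum_{B\subset Q}\lambda(\mu[B])\le N_0\lambda(\mu[Q])\le N_0\eps\mu(Q).
\]
Summing over $Q$ completes the proof.
\end{proof}

On a ball where $\mu$ is degenerate, an affine change of variables gains a small
factor. This gain converts the qualitative Lemma~\ref{degenerate} into a power law.

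\begin{proof}[Proof of Proposition~\ref{powerlaw}]
For $t>0$, let $\omega(t)$ be the least constant such that
\[
 \int_E\D(\mu_x)\dd x\le\omega(t)N(\mu,B_2)
\]
for all smooth measures $\mu$ and all $E\subset B_1$ with $|E|\le t$. It is
nondecreasing, and $\omega\le1$ because $\D(a)\le a(\Sp)$. Let
$\kappa,s\in(0,1)$ be small constants, to be chosen in this order. Suppose that
$t<s$, $E\subset B_1$, $|E|\le t$, and $N(\mu,B_2)=1$.

\smallskip\noindent
\emph{Step 1. A covering of $E$.}
The open set $O=\{\mathrm M\mathbf1_E>t/s\}$ contains almost every point of $E$.
It satisfies $|O|\le C_ns$, and $O\subset B_{3/2}$ when $s$ is small. By the
Whitney covering lemma, $O$ is covered by balls $B^i=B(x_i,r_i)$, with
$r_i=\operatorname{dist}(x_i,O^c)/10<1$, such that the balls $3B^i$ have overlap at
most $C_n$. Since $11B^i$ meets $O^c$,
\begin{equation}\label{density}
 |E\cap B^i|\le C_nr_i^n\,t/s .
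\end{equation}

\smallskip\noindent
\emph{Step 2. Thin ellipsoids.}
Fix $i$ and let the unit vector $\xi$ attain $\lambda(\mu[3B^i])$. Let $T$ multiply
$\xi$ by $(\kappa r_i)^{-1}$ and the hyperplane $\xi^\perp$ by $r_i^{-1}$. Then
\[
 \det T=\kappa^{-1}r_i^{-n},\qquad
 |T\theta|^\sigma\le r_i^{-\sigma}\bigl(1+\kappa^{-2}|\xi\cdot\theta|^\sigma\bigr)
 \quad\text{for }\theta\in\Sp .
\]
Choose a maximal set of points $y\in B^i$ that is $1$-separated for the distance
$|T(y-y')|$. The ellipsoids $y+T^{-1}B_1$ cover $B^i$. Their doubles
$y+T^{-1}B_2$ lie in $3B^i$ and have overlap at most $C_n$. Map each ellipsoid onto
$B_1$ by $x\mapsto T(x-y)$. By \eqref{density}, the image of $E\cap B^i$ has measure
at most $At$, where $A=C_n/(s\kappa)$; we may assume $A>1/s$. Apply the definition
of $\omega$ to the transformed measures, use \eqref{affine}, and sum over $y$. Since
$r_i<1$, we obtain
\[
 \int_{E\cap B^i}\D(\mu_x)\dd x
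 \le C_n\kappa^{\sigma/n}\omega(At)
 \Bigl(N(\mu,3B^i)+\kappa^{-2}\lambda(\mu[3B^i])\Bigr).
\]

\smallskip\noindent
\emph{Step 3. Iteration.}
Summing over $i$ gives
\[
 \int_E\D(\mu_x)\dd x\le C_n\kappa^{\sigma_0/n}\omega(At)
 \Bigl(1+\kappa^{-2}\sum_i\lambda(\mu[3B^i])\Bigr).
\]
Fix $\kappa$ so that $C_n\kappa^{\sigma_0/n}\le1/4$. By Lemma~\ref{degenerate}, we
can then fix $s$ so that $\sum_i\lambda(\mu[3B^i])\le\kappa^2$. Hence
$\omega(t)\le\frac12\omega(At)$ for $t<s$. It follows that
$\omega(A^{-j})\le2^{-j}$ for all $j\ge0$, which proves the proposition.
\end{proof}

\section{Periodic adjoint solutions}\label{sec:periodic}

Let $\T=\R^n/2\pi\Z^n$, with Lebesgue measure. The following inequality is a
nonlocal counterpart of Serre's inequality for divergence-free positive
tensors~\cite{Serre18}.

\begin{proposition}\label{periodic}
Assume that $\sigma=1$ or $n=2$. If $\mu$ is a smooth measure on $\T\times\Sp$ with
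$L^*\mu=0$, then
\[
 \|\D(\mu_x)\|_{L^{n/(n-1)}(\T)}\le C_n\,\mu(\T).
\]
\end{proposition}

For $\sigma=1$, the next lemma takes the place of the area formula for the gradient
map in the proof of \eqref{classical}. The sets $\Omega_x$ are suggested by the
formula of Bedford--Taylor~\cite{BT86} for complex Monge-Amp\`ere measures carried
by $\R^n$. The proof is a dimension count, in the spirit of
Landau~\cite{Landau67} and Berman~\cite{Berman09}.

\begin{lemma}\label{volume}
Let $\sigma=1$ and let $w\in C^\infty(\T)$ be real. Define
\[
 \Omega_x=\{\xi\in\R^n:\ |\xi\cdot\theta|\le1+\Delta_\theta w(x)\text{ for all }\theta\in\Sp\}.
\]
Then $\int_\T|\Omega_x|\dd x\ge|\T|\,|B_1|$.
\end{lemma}
\begin{proof}
Let $\Theta\subset\Sp$ be a finite symmetric set containing the coordinate vectors,
and set
\[
 d_x(\xi)=\max_{\theta\in\Theta}\bigl(\xi\cdot\theta-1-\Delta_\theta w(x)\bigr).
\]
As $\Theta$ increases to a dense set, the uniformly bounded sets $\{d_x\le0\}$
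decrease to $\Omega_x$. It is therefore enough to prove the inequality for
$\{d_x\le0\}$. Constants in this proof may depend on $w$ and $\Theta$.

\smallskip\noindent
\emph{Step 1. A space of weighted polynomials.}
For a large integer $k$, let $\mathcal V\subset L^2(\T;\mathbb C)$ consist of the
functions $e^{-kw}P$, where $P$ is a trigonometric polynomial with frequencies
$|j|\le k$. Then $k^{-n}\dim\mathcal V\to|B_1|$. Let $\Pi$ be the orthogonal
projection onto $\mathcal V$.

For $\theta\in\Theta$, define the real smooth function $w_\theta$ by
$\widehat{w_\theta}(j)=i\operatorname{sgn}(j\cdot\theta)\widehat w(j)$. Then
\begin{equation}\label{conjugate}
 \theta\cdot\nabla w_\theta=\Delta_\theta w .
\end{equation}
The frequencies of $w+iw_\theta$ lie in $\{j\cdot\theta\le0\}$. This set is closed
under addition, so it also contains the frequencies of $e^{-k(w+iw_\theta)}$.
Consequently,
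\begin{equation}\label{halfspace}
 e^{-ikw_\theta}\phi\ \text{ has frequencies in }\{j\cdot\theta\le k\}
 \quad\text{for every }\phi\in\mathcal V .
\end{equation}

\smallskip\noindent
\emph{Step 2. Wave packets.}
Fix $\gamma\in C_c^\infty(B_1)$ with $\|\gamma\|_2=1$. For $x\in\T$ and $j\in\Z^n$,
let
\[
 \psi_{x,j}(y)=k^{n/4}\gamma\bigl(\sqrt k(y-x)\bigr)e^{ij\cdot y},
\]
regarded as a unit vector in $L^2(\T)$. By Parseval's identity,
$\int_\T\sum_j|\langle\phi,\psi_{x,j}\rangle|^2\dd x=|\T|\,\|\phi\|_2^2$. Summing
over an orthonormal basis of $\mathcal V$ gives
\begin{equation}\label{trace}
 |\T|\dim\mathcal V=\int_\T\sum_j\|\Pi\psi_{x,j}\|_2^2\dd x .
\end{equation}
Suppose that $d=d_x(j/k)>0$, and let $\theta$ attain the maximum in its definition.
By Taylor's formula,
\[
 e^{-ikw_\theta(y)}\psi_{x,j}(y)=k^{n/4}\widetilde\gamma\bigl(\sqrt k(y-x)\bigr)e^{ij_0\cdot y},
 \qquad j_0=j-k\nabla w_\theta(x),
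\]
where $\widetilde\gamma$ is supported in $B_1$ and has derivatives bounded
independently of $k,x,j$. The Fourier coefficient of this function at $j'$ is thus
$O\bigl(k^{-n/4}(1+|j'-j_0|/\sqrt k)^{-N}\bigr)$ for every $N$. By
\eqref{conjugate}, $j_0\cdot\theta=k+kd$. Hence $|j'-j_0|\ge kd$ for every $j'$ in
the half-space \eqref{halfspace}. Summing the squares of these coefficients, we
conclude that for all $x$ and $j$,
\begin{equation}\label{packet}
 \|\Pi\psi_{x,j}\|_2^2\le\min\Bigl\{1,\,C\bigl(\sqrt k\,d_x(j/k)^+\bigr)^{-n-1}\Bigr\}.
\end{equation}

\smallskip\noindent
\emph{Step 3. Passage to the limit.}
Fix $t\ge1$. For $k\ge t^2$ we may replace $\sqrt k$ by $t$ in \eqref{packet}.
Divide \eqref{trace} by $k^n$. Since $d_x(\xi)\ge|\xi|/\sqrt n-C$, the resulting
Riemann sums converge, and
\[
 |\T|\,|B_1|\le\int_\T\int_{\R^n}\min\bigl\{1,C(t\,d_x(\xi)^+)^{-n-1}\bigr\}\dd\xi\dd x .
\]
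As $t\to\infty$, the right-hand side tends to $\int_\T|\{d_x\le0\}|\dd x$.
\end{proof}

In the plane we use instead the Fourier series
\begin{equation}\label{series}
 |\sin\phi|^\sigma=\kappa_\sigma\Bigl(1-\sum_{l\ne0}\gamma_le^{2il\phi}\Bigr),
 \qquad 0<\gamma_l\le C|l|^{-1-\sigma},\qquad\sum_{l\ne0}\gamma_l=1 ,
\end{equation}
where $\kappa_\sigma>0$. Indeed, the coefficient of $e^{2il\phi}$ in
$|2\sin\phi|^\sigma$ is
\[
 \frac{(-1)^l\,\Gamma(1+\sigma)}{\Gamma(1+\sigma/2+l)\,\Gamma(1+\sigma/2-l)},
\]
which is negative for $l\ne0$ because $0<\sigma<2$. Setting $\phi=0$ gives
$\sum\gamma_l=1$.

\begin{proof}[Proof of Proposition~\ref{periodic}]
Write $D(x)=\D(\mu_x)$.

\smallskip\noindent
\emph{Case 1. $\sigma=1$.}
Adding $\eps\dd x\dd\theta$ to $\mu$ preserves the equation $L^*\mu=0$. We may
therefore assume that $\mu\ge\eps\dd x\dd\theta$, so that $D$ is bounded above and
below. Let $\mathcal Lw(x)=\int\Delta_\theta w(x)\,\mu_x(d\theta)$. This operator
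maps $H^{s+1}(\T)$ to $H^s(\T)$ for every $s$, and $\int_\T\mathcal Lw=0$ for every
smooth $w$. Applying this identity to $w^2$ gives
\[
 -\int_\T w\mathcal Lw
 =\frac{c_1}2\int\!\!\int_\R\frac{(w(x+r\theta)-w(x))^2}{r^2}\dd r\dd\mu
 \ge c\eps\|w\|_{\dot H^{1/2}}^2 .
\]
By the Lax-Milgram theorem, $\mathcal L$ is an isomorphism between the mean-zero
subspaces of $H^{1/2}$ and $H^{-1/2}$. Its commutators with derivatives are
operators of the same form, with signed smooth coefficients. Difference quotients
then show that smooth data give smooth solutions.

Let $h>0$ be smooth with $\int_\T h=\mu(\T)$, and solve
$\mu_x(\Sp)+\mathcal Lw=h$. Let $\Omega_x$ be as in Lemma~\ref{volume}. If
$|\Omega_x|>0$, then by John's theorem $\Omega_x$ contains an ellipsoid
$c_n|\Omega_x|^{1/n}TB_1$, with $T$ symmetric and $\det T=1$. This means that
$1+\Delta_\theta w(x)\ge c_n|\Omega_x|^{1/n}|T\theta|$ for all $\theta\in\Sp$.
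Integrating against $\mu_x$ gives $h(x)\ge c_n|\Omega_x|^{1/n}D(x)$. By
Lemma~\ref{volume},
\[
 \int_\T(h/D)^n\dd x\ge c_n .
\]
Let $h$ tend in $L^n$ to $\mu(\T)D^{n/(n-1)}/\int D^{n/(n-1)}$. We obtain
$\mu(\T)^n\ge c_n\bigl(\int D^{n/(n-1)}\bigr)^{n-1}$, as required.

\smallskip\noindent
\emph{Case 2. $n=2$.}
Write $\theta=e^{i\phi}$. For a complex measure $\nu$ on $\Sp$, set
$\nu_l=\int e^{2il\phi}\dd\nu$. By \eqref{series},
\[
 \mathcal Q(\nu):=\iint|\det(\theta,\theta')|^\sigma\,\nu(d\theta)\,\overline\nu(d\theta')
 =\kappa_\sigma\Bigl(|\nu_0|^2-\sum_{l\ne0}\gamma_l|\nu_l|^2\Bigr).
\]
If $\int|\xi\cdot\theta|^\sigma\dd\nu=0$ for some $\xi\ne0$, then \eqref{series}
gives $|\nu_0|\le\sum\gamma_l|\nu_l|$. Hence $\mathcal Q(\nu)\le0$ by the
Cauchy-Schwarz inequality. Since $L^*\mu=0$, this applies to the Fourier
coefficient of $x\mapsto\mu_x$ at every nonzero frequency. Parseval's identity
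yields
\[
 \int_\T\mathcal Q(\mu_x)\dd x\le|\T|^{-1}\mathcal Q(\mu[\T])\le|\T|^{-1}\mu(\T)^2 .
\]
Finally, let $a\ge0$ and let $\xi$ attain $\lambda(a)$. Take in
\eqref{determinant} the map with eigenvalue $t$ on $\xi$ and $1/t$ on $\xi^\perp$.
This gives $2\D(a)\le t^\sigma\lambda(a)+t^{-\sigma}a(\Sp)$ for all $t>0$. Thus
$\D(a)^2\le\lambda(a)a(\Sp)\le\mathcal Q(a)$, and the proposition follows.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{main}]
Set $p=2/\vartheta$, with $\vartheta$ from Proposition~\ref{powerlaw}.

\smallskip\noindent
\emph{Step 1. The adjoint estimate.}
After a dilation, Proposition~\ref{powerlaw} gives
$\int_E\D(\mu_x)\dd x\le C|E|^\vartheta N(\mu,\R^n)$ for $E\subset B_2$. If
$f\ge0$ and $\|f\|_p=1$, then
$|\{f>t\}\cap B_2|^\vartheta\le C\min\{1,t^{-2}\}$. Integrating in $t$, we obtain
\begin{equation}\label{adjointLp}
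 \int_{B_2}f(x)\D(\mu_x)\dd x\le C\|f\|_pN(\mu,\R^n).
\end{equation}

\smallskip\noindent
\emph{Step 2. A barrier for all operators at once.}
We claim that for every $0\le f\in C_c(\R^n)$ there exists $v\in C_c^\infty(\R^n)$
with
\begin{equation}\label{barrier}
 \|v\|_\infty\le C\|f\|_p,\qquad
 L_av\ge\D(a)f\ \text{ on }\overline{B_1}\text{ for every measure }a .
\end{equation}
We may assume that $\|f\|_p=1$. For a probability measure $\pi$ on
$X=\overline{B_1}\times\mathcal P$, set
\[
 m(\pi)=\sup\Bigl\{\int L_av(x)\dd\pi(x,a):\ v\in C_c^\infty(\R^n),\ |v|\le1\Bigr\}.
\]
By \eqref{zeta}, $m(\pi)\ge c>0$. By \eqref{mollify},
$N(\mu^s,\R^n)\le1+m(\pi)\le Cm(\pi)$. Apply \eqref{adjointLp} to $\mu^s$, use
\eqref{mollify} again, and let $s\to0$. This gives
$\int f(x)\D(a)\dd\pi\le C_0m(\pi)$. Hence, for every $\pi$,
\[
 \sup_{|v|\le2C_0}\int\bigl(L_av(x)-f(x)\D(a)\bigr)\dd\pi\ge C_0m(\pi)\ge C_0c>0 .
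\]
The integrands are lower semicontinuous on $X$ and form a convex set. By
\eqref{minimax}, one of them is positive on all of $X$. Since both sides of the
inequality in \eqref{barrier} are homogeneous in $a$, the claim follows.

\smallskip\noindent
\emph{Step 3. Comparison.}
Let $u\in\mathcal U$ and $k>0$, and let $f\in C_c(B_1)$ majorize
$F_u\mathbf1_{\{u\ge k\}}$. Lemma~\ref{comparison} and \eqref{barrier} give
$\sup u\le k+C\|f\|_p$. Let $f$ decrease to $F_u\mathbf1_{\{u\ge k\}}$, and then let
$k\to0$. This proves \eqref{abpF}, and hence \eqref{abp}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{mongeampere}]
Let $a_0=c_\sigma^{-1}d\theta$. The substitution $y=Az$ and \eqref{covariance} show
that $\mathcal Mw=\inf_{\det A=1}L_{Aa_0}w$, and $\D(Aa_0)=\D(a_0)\ge c$. Hence
$F_{-w}\le C(\mathcal Mw)^+$, and \eqref{abpF} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{krylov}]
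By a stopping argument, we may assume that $A_t$ is bounded. Let
$0\le f\in C_c(B_1)$, and take $v$ from \eqref{barrier}. It\^o's formula and
\eqref{covariance} give, for every $t>0$,
\[
 2\|v\|_\infty\ge\mathbb E\int_0^{t\wedge\tau}L_{A_sa_0}v(X_s)\dd s
 \ge\D(a_0)\,\mathbb E\int_0^{t\wedge\tau}|\det A_s|^{\sigma/n}f(X_s)\dd s .
\]
Let $t\to\infty$. The weighted occupation measure on $B_1$ thus has a density in
$L^{p/(p-1)}$, so the estimate extends to all Borel functions $f\ge0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sharp}]
Let $q$ be any finite exponent in case (i), and let $q=\infty$ in case (ii).
Constants may now depend on $n,\sigma,p,q$.

\smallskip\noindent
\emph{Step 1. A periodic barrier.}
Let $0\le f\in C(\T)$ with $f\not\equiv0$, and let $\pi$ be a probability measure
on $\T\times\mathcal P$. The supremum of $\int L_av(x)\dd\pi$ over
$v\in C^\infty(\T)$ is either $+\infty$ or $0$. In the second case $L^*\mu^s=0$, so
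Proposition~\ref{periodic} and \eqref{mollify} give
$\int f(x)\D(a)\dd\pi\le C_n\|f\|_n$. Set $\Lambda=2C_n\|f\|_n$. By
\eqref{minimax}, there is $v\in C^\infty(\T)$ with
\begin{equation}\label{periodicbarrier}
 L_av\ge\D(a)f-\Lambda a(\Sp)\quad\text{on }\T\text{ for every measure }a .
\end{equation}

\smallskip\noindent
\emph{Step 2. The size of the barrier.}
We show that
\begin{equation}\label{Lq}
 \|\max v-v\|_{L^q(\T)}\le C\Lambda .
\end{equation}
On the circle, the function $G(s)=\frac1{2\pi}\sum_{j\ne0}|j|^{-\sigma}e^{ijs}$ is
bounded below and belongs to $L^q$. Indeed, it is continuous if $\sigma>1$, and it
equals $-\pi^{-1}\log|2\sin(s/2)|$ if $\sigma=1$. Suppose that $g$ is continuous on
the circle and that $\nu=\Lambda-|\partial|^\sigma g$ is a nonnegative
distribution. Then $\nu$ has mass $2\pi\Lambda$, and $g=\bar g-G*\nu$, where
$\bar g$ is the mean of $g$. Hence $\max g\le\bar g+C\Lambda$ and
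$\|\max g-g\|_q\le C\Lambda$.

By \eqref{periodicbarrier}, $\Delta_{e_i}v\ge-\Lambda$ for each $i$. Let $v_i$ be
the maximum of $v$ over the variables $x_1,\dots,x_i$, with $v_0=v$. The inequality
$\Delta_{e_i}g\ge-\Lambda$ is equivalent to $e^{t\Delta_{e_i}}g\ge g-\Lambda t$ for
all $t>0$, and so it is preserved by suprema. The one-dimensional bound therefore
applies to $v_{i-1}$ in the variable $x_i$, and gives
$\|v_i-v_{i-1}\|_q\le C\Lambda$. Summing over $i$ proves \eqref{Lq}.

\smallskip\noindent
\emph{Step 3. Sufficiency.}
Regard $B_1$ as a subset of $\T$. Let $u\in\mathcal U$ and $k>0$, and let
$f\in C_c(B_1)$ majorize $F_u\mathbf1_{\{u\ge k\}}$. By \eqref{zeta} and
\eqref{periodicbarrier}, Lemma~\ref{comparison} applies to $v-\Lambda\zeta$. Thus
$u-k\le\max v-v+C\Lambda$. Using \eqref{Lq} and letting $f$ decrease, we obtain
\begin{equation}\label{levels}
 \|(u-k)^+\|_q\le C\|F_u\|_{L^n(\{u\ge k\})}.
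\end{equation}
In case (ii), letting $k\to0$ gives \eqref{abpF} for $p=2$, and hence for all
$p\ge2$. In case (i), let $p>n$ and choose $q$ with $q(1/n-1/p)>1$. For $k'>k>0$,
\eqref{levels} and H\"older's inequality give
\[
 (k'-k)\,|\{u\ge k'\}|^{1/q}\le C\|F_u\|_{L^p(\{u>0\})}\,|\{u\ge k\}|^{1/n-1/p}.
\]
Stampacchia's lemma \cite[Chapter~II, Lemma~B.1]{KS80} now yields \eqref{abpF}.

\smallskip\noindent
\emph{Step 4. Necessity.}
Here $n\ge2$ is arbitrary. Let $\Phi(s)=|s|^{\sigma-1}$ if $\sigma>1$, and
$\Phi(s)=\log|s|$ if $\sigma=1$. This is a multiple of the fundamental solution of
$|\partial|^\sigma$ on $\R$. For small $r$, let $\Phi_r=\Phi*\eta_r$, with $\eta_r$
supported in $(-r,r)$. Set
\[
 U_r(x)=\Phi_r(1)-\Phi_r(|x|),\qquad u_r=U_r\mathbf1_{B_1}\in\mathcal U .
\]
If $r\le|x|<1$ and $\theta=x/|x|$, then $\Delta_\theta U_r(x)=0$. Since $U_r<0$
outside $\overline{B_1}$, we have $\Delta_\theta u_r(x)>0$. Thus
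$\Gamma_{u_r}\subset B_r$. By scaling,
$\Delta_\theta u_r\ge\Delta_\theta U_r\ge-C/r$ in $B_r$ for all $\theta\in\Sp$.
With $a=d\theta$, the estimate \eqref{abp} would give $u_r(0)\le Cr^{n/p-1}$. As
$r\to0$, however, $u_r(0)\to1$ if $\sigma>1$, and $u_r(0)\to\infty$ if $\sigma=1$.
Hence $p\ge n$ in the first case, and $p>n$ in the second.
\end{proof}

For the last theorem, we observe that \eqref{series} gives a condition of the type
introduced by Cordes~\cite{Cordes56}. As for second-order equations in the plane,
it holds whatever the ellipticity constants are. The passage from $L^2$ to $L^p$ is
the one familiar from the Beltrami equation.

\begin{proof}[Proof of Theorem~\ref{nirenberg}]
Constants depend only on $\sigma$ and $\lambda_0$, and we take $M=1$. Dividing each
term of \eqref{isaacs} by $a_{ij}(\Sp)\in[\lambda_0,1]$ does not change the
solutions, so we assume that $a_{ij}\in\mathcal P$. Multiplying $u$ by a cutoff
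equal to one on $B_3$ changes $L_{a_{ij}}u$ in $B_1$ by a function bounded in
$C^{0,1}$, which we absorb into $c_{ij}$. We may thus assume that $u$ and all
$c_{ij}$ are supported in $B_4$ and bounded by $C$ in $C^{0,1}(\R^2)$.

\smallskip\noindent
\emph{Step 1. The Cordes condition.}
Let $L_0=-\kappa_\sigma(-\Delta)^{\sigma/2}$, and let $\mathsf B$ be the Beurling
transform, with multiplier $\bar\xi/\xi$. For $a\in\mathcal P$, set
$\widehat a_l=\int e^{2il\phi}\dd a$. By \eqref{series},
\[
 L_aw-L_0w=-\sum_{l\ne0}(-1)^l\gamma_l\,\widehat a_l\,\mathsf B^lL_0w .
\]
We have $|\widehat a_l|\le1$. If $\lambda(a)\ge\lambda_0$, Jensen's inequality gives
\[
 1-|\widehat a_{\pm1}|=2\min_{|\xi|=1}\int(\xi\cdot\theta)^2\dd a\ge2\lambda_0^{2/\sigma}.
\]
Put $\gamma'_{\pm1}=(1-2\lambda_0^{2/\sigma})\gamma_{\pm1}$, and
$\gamma'_l=\gamma_l$ otherwise. Then $\sum\gamma_l'<1$, and for all $i,j$,
\begin{equation}\label{cordes}
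 |L_{a_{ij}}w-L_0w|\le\mathcal G(L_0w),\qquad
 \mathcal Gh:=\sum_{l\ne0}\gamma'_l|\mathsf B^lh| .
\end{equation}
The operator $\mathsf B^l$ is an isometry of $L^2$, and it has norm at most $Cl^2$
on $L^4$ by Mikhlin's theorem. By interpolation, its norm on $L^p$ is at most
$(Cl^2)^{2-4/p}$ for $2\le p\le4$. In view of the decay of $\gamma_l$, we can fix
$p>2$ so close to $2$ that $\alpha:=1-2/p<2-\sigma$ and
\begin{equation}\label{contraction}
 \|\mathcal Gh\|_p\le\varrho\|h\|_p,\qquad\text{with }2^\alpha\varrho<1 .
\end{equation}

\smallskip\noindent
\emph{Step 2. Classical approximations.}
For $k\ge1$ we solve
\begin{equation}\label{yosida}
 Iw_k=k(w_k-u)\quad\text{in }\R^2 .
\end{equation}
The operator $L_0(k-L_0)^{-1}$ has norm at most $1$ on $L^2$ and at most $2$ on
$L^\infty$, hence at most $2^\alpha$ on $L^p$. By \eqref{cordes} and
\eqref{contraction}, the map
\[
 g\longmapsto ku+(I-L_0)(k-L_0)^{-1}g
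\]
is a contraction of $L^p(\R^2)$. Comparing its fixed point $g$ with the translates
of $g$ gives $\|g(\cdot+h)-g\|_p\le C_k|h|$, so $g\in W^{1,p}$. Therefore
$w_k=(k-L_0)^{-1}g$ belongs to the Bessel potential space
$H^{1+\sigma,p}\subset C^{\sigma+\alpha}$. It tends to zero at infinity and solves
\eqref{yosida} pointwise.

Let $m_k=\|w_k-u\|_\infty$. For $\varphi\in C_c^\infty$, evaluating \eqref{yosida}
at the extrema of $w_k-\varphi$ gives $m_k\le2\|u-\varphi\|_\infty+C_\varphi/k$.
Thus $m_k\to0$. Fix a smooth $\psi\ge0$ with $\psi=0$ on $B_{3/4}$ and $\psi=2$
outside $B_{7/8}$. A positive maximum of $u-w_k-m_k\psi$ is attained at some
$x\in B_{7/8}$. By mollification, functions in $C^{\sigma+\alpha}$ may serve as test
functions, so for some such $x$,
\[
 0\le I(w_k+m_k\psi)(x)\le k(w_k-u)(x)+Cm_k .
\]
Hence $k(u-w_k)\le Cm_k$ on $B_{3/4}$. The opposite bound is proved in the same way.
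We conclude that
\begin{equation}\label{almost}
 |Iw_k|\le Cm_k\quad\text{in }B_{3/4}.
\end{equation}

\smallskip\noindent
\emph{Step 3. Estimates for differences.}
Let $0<|h|<1/8$, $z=w_k(\cdot+h)-w_k$, and $E=m_k+|h|$. Then
$\|z\|_\infty\le CE$, and \eqref{almost} gives
\[
 \inf_{i,j}L_{a_{ij}}z\le CE,\qquad\sup_{i,j}L_{a_{ij}}z\ge-CE\quad\text{in }B_{5/8}.
\]
For $1/2\le s<t\le5/8$, let $\chi$ be a standard cutoff equal to one on $B_s$ and
supported in $B_{(s+t)/2}$. Put $\gamma=\sigma-1+\alpha/2$. Since $1+\gamma>\sigma$,
\eqref{leibniz} shows that for all $\theta\in\Sp$ and $x\in\R^2$,
\[
 |\Delta_\theta(\chi z)-\chi\Delta_\theta z|(x)\le H(x)
 :=\frac{C\bigl(\|z\|_{C^\gamma(B_t)}+E\bigr)}{(t-s)^3(1+|x|)^{1+\sigma}} .
\]
Thus $\inf_{i,j}L_{a_{ij}}(\chi z)\le CH$ and
$\sup_{i,j}L_{a_{ij}}(\chi z)\ge-CH$ in $\R^2$. By \eqref{cordes},
\[
 |L_0(\chi z)|\le\mathcal G(L_0(\chi z))+CH,
\]
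and \eqref{contraction} gives $\|L_0(\chi z)\|_p\le C\|H\|_p$. The embedding
$H^{\sigma,p}\subset C^{\sigma-1+\alpha}$ and interpolation between H\"older norms
yield
\[
 \|z\|_{C^{\sigma-1+\alpha}(B_s)}
 \le\tfrac12\|z\|_{C^{\sigma-1+\alpha}(B_t)}+C(t-s)^{-C}E .
\]
By the standard iteration lemma \cite[Lemma~6.1]{Giusti03},
$\|z\|_{C^{\sigma-1+\alpha}(B_{1/2})}\le CE$. Letting $k\to\infty$, we obtain
\[
 \|u(\cdot+h)-u\|_{C^{\sigma-1+\alpha}(B_{1/2})}\le C|h| .
\]
Hence $\|\nabla u\|_{C^{\sigma-1+\alpha}(B_{1/2})}\le C$, which is the assertion.
\end{proof}

\appendix
\section{Singular integral bounds}\label{sec:appendix}

Bounds of this type are standard in the $L^p$ theory of stable operators. We give
the proof because we need them uniformly in $a$ and $\sigma$, and with H\"older
dependence on $\theta$.

\begin{proof}[Proof of Proposition~\ref{singular}]
Let $m(\xi)=\int|\xi\cdot\theta|^\sigma\dd a\ge\eps|\xi|^\sigma$. Let
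$p_t(x)=t^{-n/\sigma}p_1(t^{-1/\sigma}x)$ be the kernel of $e^{tL_a}$, so that
$Rh=\int_0^\infty e^{-t}p_t*h\dd t$. Write $\|h\|_*=\int(1+|x|)^b|h|\dd x$.

The part of the symbol that comes from jumps of length at most one is
\[
 m_0(\xi)=2c_\sigma\int_\Sp\int_0^1(1-\cos(r\xi\cdot\theta))\frac{dr}{r^{1+\sigma}}\,a(d\theta).
\]
It satisfies $m_0\ge\eps|\xi|^\sigma-C$ and $|\nabla m_0|\le C|\xi|$, and its higher
derivatives are bounded. Hence $e^{-m_0}$ lies in a bounded subset of the Schwartz
class. The factor $e^{-(m-m_0)}$ is the Fourier transform of a compound Poisson law,
whose moment of order $b$ is at most
$2c_\sigma\int_1^\infty r^{b-1-\sigma}\dd r\le C$. Therefore
\begin{equation}\label{heat}
 \|D^jp_1\|_\infty+\|D^jp_1\|_*\le C_j,\qquad j\ge0 .
\end{equation}

\noindent(i) Let $r\in\{n/b,\infty\}$; note that $n/b$ is conjugate to $q$. By
\eqref{heat} and scaling,
\[
 \|p_t*\varphi\|_{C^{\sigma/2}}\le C(1+t^{-1/2})t^{-n/(\sigma r)}\|\varphi\|_r
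 \le C(1+t^{-3/4})\|\varphi\|_r .
\]
By duality, $\|p_t*h\|_1+\|p_t*h\|_q\le C(1+t^{-3/4})$. Integrating against
$e^{-t}$ proves (i).

\medskip\noindent(ii) and (iii) Let $K$ be either $K_\theta$ or
$K_\theta-K_{\theta'}$. Accordingly, let $k=\Delta_\theta p_1$ and $d=1$, or
$k=(\Delta_\theta-\Delta_{\theta'})p_1$ and $d=|\theta-\theta'|^b$. The multiplier
of $K_\theta$ is $-|\xi\cdot\theta|^\sigma/(1+m(\xi))$, so $K$ has norm at most $Cd$
on $L^2$. For $\varphi=p_1$ or $\varphi=\nabla p_1$, Taylor's formula and
\eqref{heat} give
\[
 \|\delta_{r\theta}\varphi\|_*\le C\min\{r^2,r^b\},\qquad
 \|\delta_{r\theta}\varphi-\delta_{r\theta'}\varphi\|_*
 \le C|\theta-\theta'|^b\min\{r^2,r^{2b}\}.
\]
In the second bound, for $r\ge1$, we used
$\min\{1,r|\theta-\theta'|\}\le r^b|\theta-\theta'|^b$. Since $2b\le\sigma/2$,
integration in $r$ yields $\|k\|_*+\|\nabla k\|_*\le Cd$.

Away from the origin, $K$ has the kernel
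\[
 K(x)=\sigma\int_0^\infty e^{-s^\sigma}s^{-n}k(x/s)\,\frac{ds}s .
\]
Hence, for $A\ge2$ and $y\ne0$,
\begin{align*}
 \int_{|x|\ge A|y|}|K(x-y)-K(x)|\dd x
 &\le Cd\int_0^\infty\min\Bigl\{\frac{|y|}s,\Bigl(\frac s{A|y|}\Bigr)^b\Bigr\}\frac{ds}s\\
 &\le Cd\,A^{-b/(1+b)} .
\end{align*}
With $A=2$ this is H\"ormander's condition, and (ii) follows from the
Calder\'on-Zygmund theorem \cite[Theorem~5.3.3]{Grafakos14}. For (iii), place the
center of $P$ at the origin. For $x\notin AP$ we have
$Kh(x)=\int_P(K(x-y)-K(x))h(y)\dd y$, and $|x|\ge A|y|/\sqrt n$ for all $y\in P$.
The same bound then gives (iii).
\end{proof}

\end{document}
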